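# Gevrey and analytic smoothing for the non-cutoff Boltzmann equation far from equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** Imbert and Silvestre proved C^∞ estimates for the inhomogeneous non-cutoff Boltzmann equation, conditional on bounds for the mass, energy and entropy densities. We show that the same hypotheses give Gevrey regularity in (x,v) when γ ≥ −s. The order is 1/κ, where κ = min{1, 2s, 2s+γ}, so the solution is real analytic when κ = 1. No smallness or exponential decay is assumed, and the condition γ ≥ −s is sharp. As a consequence, the Gevrey smoothing conjecture for homogeneous weak solutions holds for all hard inverse-power-law potentials in three dimensions.

## 1. Introduction

We consider

$$\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad (x,v)\in\mathbb T^d\times\mathbb R^d,\quad d\ge2,\tag{1.1}$$

$$Q(g,F)(v)=\int_{\mathbb R^d}\int_{\mathbb S^{d-1}}|v-w|^\gamma\, b(\cos\theta)\,\big(g(w')F(v')-g(w)F(v)\big)\,d\sigma\,dw .$$

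Here $v',w'=\frac{v+w}2\pm\frac{|v-w|}2\sigma$, and θ is the angle between σ and v−w. After the usual symmetrisation, b is supported in θ ≤ π/2. On that range we assume

$$b(\cos\theta)\approx\theta^{-(d-1)-2s},\qquad 0<s<1 .$$

The hydrodynamic bounds, required at every (t,x), are

$$0<m_0\le\int f\,dv\le M_0,\qquad\int f|v|^2dv\le E_0,\qquad\int f\log f\,dv\le H_0.\tag{H}$$

A function belongs to the Gevrey class $G^\nu$ if its derivatives of order n are uniformly bounded by $C^{n+1}(n!)^\nu$. The model equation $\partial_tf+v\cdot\nabla_xf+(-\Delta_v)^sf=0$ regularises into $G^{1/(2s)}$. The Gevrey smoothing conjecture, which goes back to Desvillettes and is formulated in [2], predicts the same for homogeneous weak solutions with finite mass, energy and entropy.

### Previous results

**Homogeneous equation.** Barbaroux, Hundertmark, Ried and Vugalter proved Gevrey smoothing of weak solutions for Maxwellian molecules, γ = 0 [2], and its analogue for Debye–Yukawa kernels [1]. For γ ≠ 0, Alexandre, Morimoto, Ukai, Xu and Yang proved C^∞ smoothing of weak solutions [4]. The Gevrey results of Morimoto–Ukai [15] and Zhang–Yin [17] assume Maxwellian decay.

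**Inhomogeneous equation with exponential tails.** For small Gaussian-weighted perturbations of a Maxwellian, Duan, Li and Liu obtained the order 1+1/(2s) [7]. Chen, Li and Xu improved this to max{1, 1/(2s)} for hard potentials [6], and Li, Liu and Wang found the sharp short-time radius [14]. He, Ji and Li treated local solutions with exponential tails for soft potentials [10].

**Large solutions with polynomial tails.** Imbert and Silvestre proved C^∞ estimates under (H) [12]. Li, Li and Xu recently constructed local solutions in this setting for hard potentials. They remark that analytic or Gevrey smoothing "remains out of reach" [13, §1.1].

### Results

Put

$$\kappa=\min\{1,\ 2s,\ 2s+\gamma\},\qquad \nu=1/\kappa,\qquad\langle v\rangle=(1+|v|^2)^{1/2}.$$

Let $\mathcal S$ be the space of smooth functions whose derivatives all decay faster than any power of |v|.

**Theorem 1.** Let −s ≤ γ ≤ 2, and let $0\le f\in C^1([0,T];\mathcal S)$ solve (1.1) and satisfy (H). For every sufficiently large even k there are L and M such that

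$$\|\langle v\rangle^k\partial_x^\alpha\partial_v^\beta f(t)\|_{L^2}\le M\,L^n\,(n!)^{\nu}\,t^{-\nu n-|\alpha|},\qquad n=|\alpha|+|\beta|,\quad 0<t\le T.\tag{1.2}$$

Consequently, for some c > 0 depending only on L, d and κ,

$$\sup_{0\le t\le T}\big\|e^{c\,(t|D_v|^\kappa+t^{1+\kappa}|D_x|^\kappa)}f(t)\big\|_{L^2}<\infty.\tag{1.3}$$

The constants depend only on d, k, the kernel, the bounds in (H), T, and bounds for finitely many $\mathcal S$-seminorms of f. If κ < 1, then L and c are independent of T and of these seminorms.

**Corollary 2 (conditional regularity).** Let γ ≥ −s and γ+2s ≤ 2. Let f be a periodic classical solution on (0,T), T ≤ ∞, in the sense of [12, Definition 2.1], satisfying (H). If γ ≤ 0, assume as in [12] that $\sup\langle v\rangle^rf(0)<\infty$ for every r.

Then f(t) is bounded in $G^{1/\kappa}(\mathbb T^d\times\mathbb R^d)$, uniformly for t ∈ [τ,T), for each τ > 0. For γ > 0 the bounds depend only on τ, d, the kernel and (H). If κ < 1, the norm in (1.3) is finite at every t ∈ (0,T), with c depending only on d, the kernel and (H).

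**Corollary 3 (homogeneous weak solutions).** Let d = 3 and 0 < γ ≤ 1, and assume that $\theta^{2+2s}b(\cos\theta)$ has a positive limit as θ → 0. Every nonzero energy-conserving weak solution with finite mass, energy and entropy [4, Definition 1.1] belongs to $G^{\max\{1,1/(2s)\}}$ for all t > 0. For −s ≤ γ ≤ 0, it belongs to $G^{1/\kappa}$ provided all its moments are locally bounded in time.

Hard inverse-power-law potentials have γ = 1−4s and s < 1/4. For them, Corollary 3 gives exactly the conjectured order 1/(2s).

**Theorem 4 (sharpness).** Consider the homogeneous equation with d = 3 and −1 < γ ≤ 1. In each case below there is a weak solution with positive Schwartz datum and locally bounded moments of all orders that has the stated property.

(a) Let γ < −s, and let $(\Gamma_n)$ be any sequence. For every t > 0, $\|\nabla^nf(t)\|_\infty\ge\Gamma_n$ for infinitely many n.

(b) Let γ ≥ −s and κ′ > min{2s, 2s+γ}. For every c > 0, $\sup_{0<t\le1}\|e^{ct|D_v|^{\kappa'}}f(t)\|_{L^2}=\infty$.

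If γ > −2s and b is as in Corollary 3, the solution in (a) is Schwartz for t > 0 by [4]. With $\Gamma_n=e^{n^2}$ it lies in no Gevrey class. So the threshold γ = −s cannot be lowered.

Part (b) concerns estimates that are uniform down to t = 0. It does not exclude better regularity at a fixed positive time. We make no claim about regularity beyond analyticity when s > 1/2.

### Method

The induction is adapted from [1]. There, a rapidly growing frequency weight is truncated. An *enhanced subadditivity* inequality puts a strictly weaker weight on the low-frequency factor of the nonlinearity. The truncation is then removed by an induction in which the bound does not grow. We truncate the number of derivatives instead of the frequency (Lemma 9). The enhanced subadditivity (5.2) makes the radius independent of the smoothness norms of the solution. The derivatives are taken along the vector fields of Chen, Li and Xu [6].

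The scheme needs a trilinear estimate that loses no velocity weight. The available estimate [8] contains a term $\|\langle v\rangle^{s+\gamma/2}h\|_{L^2}$, which the dissipation does not control when tails are polynomial; see [13, §1.3]. We remove this loss by using the radial part of a collision, a contraction by cos(θ/2). It supplies additional dissipation of size $\langle v\rangle^\gamma|v\cdot D_v|^s$. This controls the antisymmetric part of the operator and explains the threshold γ = −s.

The separation of radial and spherical motion appears in [8]. The use of a large polynomial weight in Section 4 follows [5, 11].

## 2. Notation

Functions are real-valued, and ‖·‖ is the $L^2_v$ norm. Through Section 6 we assume −s ≤ γ ≤ 2. Constants c and C depend only on d, k, the kernel and (H). Constants $C_f$ may also depend on T and on finitely many seminorms of f.

Write z = v−w, a = sin(θ/2), p = cos(θ/2) and u′ = u(v′). Write $\sigma=\cos\theta\,z/|z|+\sin\theta\,e$ with a unit vector e ⊥ z, and let $\mathbb E$ be the mean over e. Then

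$$\int b\,\psi\,d\sigma=\int_0^{\pi/2}\mathbb E\psi\;b_0(\theta)\,d\theta,\qquad b_0\approx\theta^{-1-2s},$$

and

$$v'-w=p^2z+ap|z|e,\qquad v'-v=-a^2z+ap|z|e.\tag{2.1}$$

These vectors have lengths p|z| and a|z|. Since $|z||w\cdot e|\le|z\wedge w|=|v\wedge w|$, we also have

$$\langle v'\rangle^2=p^2\langle v\rangle^2+a^2\langle w\rangle^2+\zeta,\qquad \mathbb E\zeta=0,\quad|\zeta|\le2a|w|\min(|v|,|z|),\tag{2.2}$$

where ζ = 2ap|z| w·e. Polar coordinates and rotation invariance give

$$\int\mathbb E\,\varphi(\lambda_1z+\lambda_2|z|e)\,dz=(\lambda_1^2+\lambda_2^2)^{-d/2}\int\varphi\,dz.\tag{2.3}$$

Every point of the segment [v,v′] has the form $w+\lambda_1z+\lambda_2|z|e$ with $\frac12\le\lambda_1^2+\lambda_2^2\le1$. We often use

$$\int\min(1,A\theta^2)\,b_0\,d\theta\le CA^s,\tag{2.4}$$

and the corresponding lower bound for A ≥ 1.

For fixed w define

$$[\psi]_w=\iint|z|^\gamma\,\mathbb E\psi\;dv\,b_0\,d\theta,\qquad P_w(u)=\int|z|^\gamma u^2dv,\qquad\Phi_w(u)=[(u'-u)^2]_w+P_w(u).$$

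Let $[\cdot]^0_w$ be the same integral without the factor $|z|^\gamma$, and put $\mathcal E_w(U)=[(U'-U)^2]^0_w$. The weak form of Q is

$$\langle Q(g,F),h\rangle=\int g(w)\,[F(h'-h)]_w\,dw.$$

Singular integrals are understood as limits of the integrals over θ > ε.

The map $Q:\mathcal S\times\mathcal S\to\mathcal S$ is continuous. Indeed, σ ↦ g(w′)F(v′) has a C² norm that decays rapidly in (v,w), and Q obeys Leibniz's rule by translation invariance.

Our dissipation norm is

$$|||u|||^2=\mathcal E_0(U)+\|U\|_{H^s}^2+\|u\|^2,\qquad U=\langle v\rangle^{\gamma/2}u.$$

It is a Hilbert norm. It is finite on $\mathcal S$, since integration along [v,v′] and (2.3) give $\mathcal E_0(U)\le C\||v|\nabla U\|^2$.

## 3. Estimates without loss of weight

**Lemma 5 (sector condition).** For all w,

$$|[F(h'-h)]_w|\le C\,\Phi_w(F)^{1/2}\Phi_w(h)^{1/2}.$$

*Proof.* By translation we may take w = 0. For $\omega\in\mathbb S^{d-1}$, let $\tilde h(\lambda,\omega)$ be the Fourier transform in y of $e^{(d+\gamma)y/2}h(e^y\omega)$. The map $h\mapsto\tilde h$ is unitary from $L^2(|z|^\gamma dz)$ to $L^2(\mathbb R;L^2(\mathbb S^{d-1}))$.

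Let $M_\theta$ average a function on the sphere over the points at angular distance θ/2. It is a self-adjoint contraction. By (2.1), the operator $T_\theta h=\mathbb Eh'$ becomes

$$p^{-(d+\gamma)/2}e^{-i\lambda\ell}M_\theta,\qquad\ell=-\log p\approx\theta^2.$$

Hence, in operator norm,

$$1-T_\theta=\big(1-\cos(\lambda\ell)M_\theta\big)+i\sin(\lambda\ell)M_\theta+O(\theta^2).\tag{3.1}$$

The first term is a nonnegative operator. Put

$$S(h)=\iint\big\langle(1-\cos(\lambda\ell)M_\theta)\tilde h,\tilde h\big\rangle\,b_0\,d\theta\,d\lambda.$$

Expanding the square and using (2.3) gives $[(h'-h)^2]_0=2S(h)+O(P_0(h))$.

We also have $1-\cos(\lambda\ell)M_\theta\ge1-|\cos\lambda\ell|$. For large |λ|, the angles with ½ ≤ |λ|ℓ ≤ 1 have $b_0\,d\theta$-measure at least $c|\lambda|^s$. Therefore

$$S(h)+\int|\lambda|^s\|\tilde h(\lambda)\|^2_{L^2(\mathbb S^{d-1})}d\lambda\le C\,\Phi_0(h).\tag{3.2}$$

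Now apply (3.1) to h, pair with F, and integrate in θ. The first term contributes at most $S(F)^{1/2}S(h)^{1/2}$. The second is controlled by (3.2), because $\int|\sin\lambda\ell|\,b_0\,d\theta\le C|\lambda|^s$ by (2.4). The last contributes at most $CP_0(F)^{1/2}P_0(h)^{1/2}$. ∎

**Lemma 6 (comparison).**

(a) $\Phi_w(u)\le C\langle w\rangle^8|||u|||^2$.

(b) If g ≥ 0 satisfies (H), then $\int g(w)\Phi_w(u)\,dw+\|u\|^2\ge c\,|||u|||^2$.

*Proof. Step 1: moving the centre.* Bobylev's identity [3, Proposition 1], applied to a point mass at w, reads

$$\mathcal E_w(U)=\iint b\Big(\frac{\xi}{|\xi|}\cdot\sigma\Big)\,\big|\hat U(\xi^+)-e^{iw\cdot\xi^-}\hat U(\xi)\big|^2d\sigma\,d\xi,\qquad\xi^\pm=\frac{\xi\pm|\xi|\sigma}2,\tag{3.3}$$

with the unitary Fourier transform. Since $|\xi^-|=a|\xi|$, (2.4) gives

$$|\mathcal E_w(U)^{1/2}-\mathcal E_0(U)^{1/2}|\le C|w|^s\|U\|_{H^s}.\tag{3.4}$$

*Step 2: small relative velocities.* We claim that

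$$[\mathbf 1_{|z|\le r}(U'-U)^2]^0_w\le Cr^{2s}\|U\|_{H^s}^2.\tag{3.5}$$

Fix θ and split U at frequency 1/(rθ). For the high frequencies use $(U'-U)^2\le2U'^2+2U^2$. For the low frequencies integrate the gradient along [v,v′], which has length at most rθ. By (2.3),

$$\int_{|z|\le r}\mathbb E(U'-U)^2dv\le C\int\min(1,r^2\theta^2|\xi|^2)\,|\hat U|^2d\xi .$$

Now (2.4) gives (3.5).

*Step 3: the kinetic factor.* Let $\mu=\langle v\rangle^{\gamma/2}$ and $\rho_w=|z|^\gamma\langle v\rangle^{-\gamma}$. Every $\bar v\in[v,v']$ satisfies $|z|\le C\langle\bar v\rangle\langle w\rangle$ and $\langle\bar v\rangle\le C\langle z\rangle\langle w\rangle$. It follows that $|\log(\mu'/\mu)|\le Ca\langle w\rangle$ and $\mu'/\mu\le C\langle w\rangle^2$. Hence $|\mu'/\mu-1|\le Ca\langle w\rangle^3$. Since

$$|z|^{\gamma/2}(u'-u)=\rho_w^{1/2}(U'-U)-|z|^{\gamma/2}(\mu'/\mu-1)u',$$

we obtain

$$\Big|[(u'-u)^2]_w^{1/2}-\big([\rho_w(U'-U)^2]^0_w\big)^{1/2}\Big|\le C\langle w\rangle^3P_w(u)^{1/2}.\tag{3.6}$$

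*Step 4: proof of (a).* We have $\rho_w\le C\langle w\rangle^2(1+|z|^{-s}\mathbf 1_{|z|\le1})$. Hardy's inequality gives $P_w(u)\le C\langle w\rangle^2\|U\|_{H^s}^2$. Using (3.4), and (3.5) with $r=2^{-j}$,

$$[\rho_w(U'-U)^2]^0_w\le C\langle w\rangle^2\Big(\mathcal E_w(U)+\sum_{j\ge0}2^{js}2^{-2js}\|U\|_{H^s}^2\Big)\le C\langle w\rangle^4|||u|||^2.$$

Together with (3.6), this proves (a).

*Step 5: proof of (b).* The bounds (H) give tightness and uniform integrability. Choose R so that $g_R=g\mathbf 1_{|w|\le R}$ has mass at least $m_0/2$. By [3, Lemma 3],

$$\int g_R\,dw-\Big|\int g_R\,e^{iw\cdot\xi}dw\Big|\ge c\min(1,|\xi|^2).$$

Inserting this in (3.3) gives $\int g_R\,\mathcal E_w(U)\,dw+\|U\|^2\ge c\|U\|_{H^s}^2$. By (3.4) we then have

$$\int g_R\,\mathcal E_w(U)\,dw+\|U\|^2\ge c\big(\mathcal E_0(U)+\|U\|_{H^s}^2\big).$$

By (3.5), for a small fixed r the contribution of |z| ≤ r can be absorbed on the right. On the set |w| ≤ R, |z| > r we have $\rho_w\ge c$. So by (3.6) the remaining integral is at most $C\int g\,\Phi_w(u)\,dw$.

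Finally, for small r, $g_R$ has mass at least $m_0/4$ outside every ball of radius r. Hence $\|U\|^2\le C\int gP_w(u)\,dw$. ∎

The next lemma has no weight on its left side, even when γ < 0.

**Lemma 7 (gain of regularity).** $\|u\|_{H^{\kappa/2}}\le C|||u|||$.

*Proof.* For γ ≥ 0, multiplication by $\langle v\rangle^{-\gamma/2}$ is bounded on $H^s$. So let −s ≤ γ < 0.

Suppose first that V is supported in ½ ≤ |v| ≤ 2. Apply (3.2) with γ = 0. It shows that $\mathcal E_0(V)+\|V\|^2$ controls s/2 derivatives in the variable y = log|v|. Moreover,

$$1-M_\theta=(1-\cos(\lambda\ell)M_\theta)-(1-\cos\lambda\ell)M_\theta,$$

so by (2.4) it also controls $\iint\langle(1-M_\theta)\tilde V,\tilde V\rangle\, b_0\,d\theta\,d\lambda$. This is comparable to the squared Gagliardo seminorm of order s in ω, restricted to angular distances at most π/4. We therefore control the $H^{s/2}$ norm on the cylinder $\mathbb R\times\mathbb S^{d-1}$, and so on the annulus. By scaling, for V supported in R/2 ≤ |v| ≤ 2R,

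$$R^s\int|\xi|^s|\hat V|^2d\xi\le C\big(\mathcal E_0(V)+\|V\|^2\big).\tag{3.7}$$

Take a smooth radial dyadic partition of unity $(\chi_j)_{j\ge0}$, and put $V_j=\chi_jU$ and $R=2^j$. Interpolation between L² and H¹ gives

$$\|u\|_{H^{\kappa/2}}^2\le C\sum_j\|\chi_ju\|_{H^{\kappa/2}}^2,\qquad\sum_j\|V_j\|_{H^s}^2\le C\|U\|_{H^s}^2.$$

Since $\sum_j|\chi_j(pv)-\chi_j(v)|^2\le C\theta^4$, we also have $\sum_j\mathcal E_0(V_j)\le C(\mathcal E_0(U)+\|U\|^2)$.

Because |γ| ≤ s, Young's inequality gives

$$R^{|\gamma|}|\xi|^{2s-|\gamma|}\le|\xi|^{2s}+R^s|\xi|^s.$$

Thus, for j ≥ 1, (3.7) yields

$$\|\chi_ju\|_{H^{\kappa/2}}^2\le CR^{|\gamma|}\|V_j\|^2_{H^{s+\gamma/2}}\le C\big(\|\chi_ju\|^2+\|V_j\|_{H^s}^2+\mathcal E_0(V_j)\big).$$

The term j = 0 is at most $C\|U\|_{H^s}^2$. Summing over j proves the lemma. ∎

## 4. Polynomial weights

Let $W=\langle v\rangle^k$ with k ≥ d+11 even, and put $\mathcal L_fF=Q(f,F)+Q(F,f)$.

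**Proposition 8.** (a) For $g,F,h\in\mathcal S$ of arbitrary sign,

$$|\langle WQ(g,F),h\rangle|\le C\big(\|Wg\|\,|||WF|||+|||Wg|||\,\|WF\|\big)\,|||h|||.$$

(b) Let k be sufficiently large, depending only on d and the kernel. If $0\le f\in\mathcal S$ satisfies (H), then

$$\langle W\mathcal L_fF,WF\rangle\le-c\,|||WF|||^2+C_f\|WF\|^2.$$

*Proof.* We use the following fact twice. If $|\psi|\le aG(v)$ and $|\mathbb E\psi|\le a^2G(v)$, then writing h′ = (h′−h)+h and applying Cauchy–Schwarz gives

$$|[\psi h']_w|\le CP_w(G)^{1/2}\Phi_w(h)^{1/2}.\tag{4.1}$$

(a) We have

$$\langle WQ(g,F),h\rangle=\int g(w)\Big([WF(h'-h)]_w+[F(W'-W)h']_w\Big)dw.$$

Lemmas 5 and 6 control the first term. We split the second into two regions, neither of which depends on e.

In the region a⟨w⟩ ≤ 10⟨v⟩ we have |v′−v| ≤ 11⟨v⟩. Taylor's formula and (2.1) give

$$|W'-W|\le Ca\langle w\rangle W,\qquad|\mathbb E(W'-W)|\le Ca^2\langle w\rangle^2W.$$

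So (4.1) applies with $G=C\langle w\rangle^2|WF|$.

In the region a⟨w⟩ > 10⟨v⟩, both ⟨v⟩ and ⟨v′⟩ are at most $2\langle v\rangle+a\langle w\rangle\le\frac65a\langle w\rangle$. Hence $|W'-W|\le(6a/5)^kW(w)$. For fixed v, (2.1) and (2.3) give

$$\int|z|^\gamma\,\mathbb E\,h'^2\,dw=a^{-d-\gamma}P_v(h).$$

We apply Cauchy–Schwarz in w. Altogether,

$$|\langle WQ(g,F),h\rangle|\le C\|\langle\cdot\rangle^{10}g\|_{L^1}|||WF|||\,|||h|||+\varepsilon_k\int|F(v)|\,P_v(Wg)^{1/2}P_v(h)^{1/2}dv,\tag{4.2}$$

where

$$\varepsilon_k=\int(6a/5)^k\,a^{-(d+\gamma)/2}\,b_0\,d\theta.$$

Since $6a/5\le6/(5\sqrt2)<1$, we have $\varepsilon_k\to0$ as k → ∞. Part (a) follows from (4.2), Lemma 6(a) and $\|\langle\cdot\rangle^{10}g\|_{L^1}\le C\|Wg\|$.

(b) Put u = WF. By (4.2),

$$|\langle WQ(F,f),u\rangle|\le C_f\|u\|\,|||u|||+\varepsilon_k\int f(w)P_w(u)\,dw.\tag{4.3}$$

For the other term, write

$$\langle WQ(f,F),u\rangle=\int f(w)\Big([u(p^ku'-u)]_w+[F(W'-p^kW)u']_w\Big)dw.$$

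Fix w and θ. Put $P=P_w(u)$ and $J=\int|z|^\gamma\,\mathbb E(u'-u)^2dv$. By (2.3), $J\le C_1P$ with $C_1=2(1+2^{(d+\gamma)/2})$. We use the identity

$$u(p^ku'-u)=-\tfrac12p^k(u'-u)^2+\tfrac12p^ku'^2+(\tfrac12p^k-1)u^2.$$

With $\delta_0=1/(4C_1)$, and since k ≥ d+γ,

$$\begin{aligned}\int|z|^\gamma\,\mathbb E\,u(p^ku'-u)\,dv&=-\tfrac12p^kJ+\big(\tfrac12p^{k-d-\gamma}+\tfrac12p^k-1\big)P\\&\le-\tfrac12p^kJ-\tfrac12(1-p^k)P\\&\le-\delta_0J-\tfrac14(1-p^k)P.\end{aligned}$$

Integrating in θ gives

$$[u(p^ku'-u)]_w\le-\delta_0[(u'-u)^2]_w-\Lambda_kP_w(u),\qquad\Lambda_k=\tfrac14\int(1-p^k)\,b_0\,d\theta.\tag{4.4}$$

Here $\delta_0$ is independent of k, and $\Lambda_k\to\infty$ by monotone convergence.

By (2.2), $W'=(p^2\langle v\rangle^2+\Delta)^{k/2}$, with $|\Delta|\le3a\langle w\rangle^2\langle v\rangle$ and $\mathbb E\Delta=a^2\langle w\rangle^2$. The binomial formula shows that $\psi=F(W'-p^kW)$ satisfies the hypotheses of (4.1) with $G=C\langle w\rangle^k|u|/\langle v\rangle$. Hence

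$$|[\psi u']_w|\le\tfrac{\delta_0}2\Phi_w(u)+C\langle w\rangle^{2k}P_w(u/\langle v\rangle).\tag{4.5}$$

We have $\int f(w)\langle w\rangle^{2k}|v-w|^\gamma dw\le C_f\langle v\rangle^\gamma$ and γ ≤ 2. So the last term of (4.5), integrated against f, is at most $C_f\|u\|^2$.

Choose k so large that $\Lambda_k\ge\delta_0+\varepsilon_k$. Then (4.3)–(4.5) give

$$\langle W\mathcal L_fF,u\rangle\le-\tfrac{\delta_0}2\int f\,\Phi_w(u)\,dw+C_f\|u\|\,|||u|||.$$

Lemma 6(b) and Young's inequality finish the proof. ∎

## 5. The induction

**Lemma 9.** Let ν, A, B ≥ 1. Suppose that $z_n\ge0$ and, for all n ≥ 1,

$$z_n\le(An^\nu+Bn)\,z_{n-1}+B\sum_{j=1}^{n-1}\binom njz_jz_{n-j}.\tag{5.1}$$

Then $z_n\le ML^n(n!)^\nu$, where L and M depend only on ν, A, B and an upper bound for $z_0$. If ν > 1, one can take L = 2A.

*Proof. Step 1: some radius.* This is the classical majorant argument. Let ε = 1/(32B) and $L_0=(A+B)\max(8,z_0/\varepsilon)$. We claim that

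$$z_n\le\varepsilon L_0^n(n!)^\nu n^{-2}\qquad(n\ge1).$$

This holds for n = 1. For n ≥ 2, the induction hypothesis bounds the linear term of (5.1) by $4(A+B)/L_0\le\frac12$ times the claimed bound. Since $\binom nj^{1-\nu}\le1$ and $\sum_jn^2j^{-2}(n-j)^{-2}\le16$, the quadratic term is at most 16Bε = ½ times the claimed bound.

*Step 2: improving the radius.* Let ν > 1, and put δ = (ν−1)/4 and $\omega_L(n)=L^{-n}(n!)^{-\nu}$. For 1 ≤ j ≤ n/2 we have $\binom nj\ge\max(n,2^j)$. This gives the enhanced subadditivity inequality

$$\binom nj\omega_L(n)=\binom nj^{-4\delta}\omega_L(j)\,\omega_L(n-j)\le n^{-\delta}2^{-\delta j}\,\omega_{4^\delta L}(j)\,\omega_L(n-j).\tag{5.2}$$

The factor with fewer derivatives carries the strictly weaker weight $\omega_{4^\delta L}$.

Suppose that L ≥ 2A and $\sup_n\omega_{4^\delta L}(n)z_n\le M_1$. Put $y_n=\omega_L(n)z_n$. By (5.1) and (5.2),

$$y_n\le\Big(\frac12+Bn^{1-\nu}+\frac{2BM_1}{2^\delta-1}\,n^{-\delta}\Big)\max_{i<n}y_i.$$

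The bracket is at most 1 for $n\ge n_0(\nu,B,M_1)$. From then on the running maximum does not increase, so $\sup_ny_n\le4^{\delta n_0}M_1$.

Choose an integer J ≥ 0 with $2A\cdot4^{\delta J}\ge L_0$. Starting from Step 1 and applying this improvement J times, we reach L = 2A. ∎

## 6. Proof of Theorem 1 and its corollaries

**Step 1: norms in x.** Fix k as in Proposition 8. For 0 < η ≤ 1 define

$$\|u\|_X^2=\sum_{|l|\le d+1}\eta^{2|l|}\int\|\partial_x^lu\|^2dx,\qquad\|u\|_Y^2=\sum_{|l|\le d+1}\eta^{2|l|}\int|||\partial_x^lu|||^2dx.$$

Apply $\partial_x^l$ to $\mathcal L_fF$. The terms in which no derivative falls on f are handled by Proposition 8(b), pointwise in x. By Proposition 8(a), the others contribute at most $C_f\eta\|WF\|_Y^2$. Fixing η small, we obtain

$$\langle W\mathcal L_fF,WF\rangle_X\le-c\|WF\|_Y^2+K\|WF\|_X^2.\tag{6.1}$$

Here η and K ≥ 0 depend on the seminorms of f, but c does not.

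Proposition 8(a) also gives

$$|\langle WQ(g,F),h\rangle_X|\le C_f\big(\|Wg\|_X\|WF\|_Y+\|Wg\|_Y\|WF\|_X\big)\|h\|_Y.\tag{6.2}$$

Indeed, in each Leibniz term one factor carries at most (d+1)/2 derivatives. It is bounded in $L^\infty_x$ by the Sobolev embedding for Hilbert-valued functions.

**Step 2: vector fields.** Fix τ ∈ (0,T] and put $\bar t=t/\tau$ for 0 ≤ t ≤ τ. Let q = ⌈2/κ⌉. Following [6], define

$$H_{i,m}=\bar t^{\,m}\Big(\partial_{v_i}+\frac t{m+1}\partial_{x_i}\Big),\qquad1\le i\le d,\quad m\in\{q,q+1\}.$$

These 2d fields commute with one another and obey Leibniz's rule on Q. With $\mathcal T=\partial_t+v\cdot\nabla_x$,

$$[\mathcal T,H_{i,m}]=\frac m\tau\,\bar t^{\,m-1}\partial_{v_i},\qquad\bar t^{\,q+1}\partial_{v_i}=(q+2)H_{i,q+1}-(q+1)\,\bar t\,H_{i,q}.\tag{6.3}$$

For $\alpha\in\mathbb N^{2d}$ put $u_\alpha=WH^\alpha f$, and set

$$x_n=\max_{|\alpha|=n}\Big(\sup_{t\le\tau}e^{-Kt}\|u_\alpha\|_X+\|e^{-Kt}u_\alpha\|_{L^2(0,\tau;Y)}\Big).$$

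Every $x_n$ is finite, and $x_0\le C_f$. For |α| = n ≥ 1 we have $u_\alpha(0)=0$ and

$$\begin{aligned}\mathcal Tu_\alpha={}&W\mathcal L_fH^\alpha f+\sum_{0<\beta<\alpha}\binom\alpha\beta WQ(H^\beta f,H^{\alpha-\beta}f)\\&+\sum_{i,m}\alpha_{i,m}\frac m\tau\,\bar t^{\,m-1}\,W\partial_{v_i}H^{\alpha-e_{i,m}}f.\end{aligned}\tag{6.4}$$

**Step 3: the transport commutator.** Let |α′| = n−1. Then

$$W\partial_{v_i}H^{\alpha'}f=\partial_{v_i}u_{\alpha'}-(\partial_{v_i}W/W)\,u_{\alpha'},$$

and $\partial_{v_i}W/W$ is bounded and Lipschitz. Put $\|u\|_Z=\|\langle D_v\rangle^{\kappa/2}u\|_X$. By Lemma 7, $\|u\|_Z\le C\|u\|_Y$.

Since q−1 ≥ (q+1)(1−κ), we have

$$\bar t^{\,m-1}|\xi_i|\le(\bar t^{\,q+1}|\xi_i|)^{1-\kappa}\langle\xi\rangle^\kappa.$$

Plancherel's theorem and Hölder's inequality give

$$\bar t^{\,m-1}|\langle\partial_{v_i}u_{\alpha'},u_\alpha\rangle_X|\le\|\bar t^{\,q+1}\partial_{v_i}u_{\alpha'}\|_Z^{1-\kappa}\,\|u_{\alpha'}\|_Z^\kappa\,\|u_\alpha\|_Z.$$

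By (6.3), $\bar t^{\,q+1}\partial_{v_i}u_{\alpha'}$ is a combination, with bounded coefficients, of two functions $u_\beta$ with |β| = n and of $(\partial_{v_i}W/W)u_{\alpha'}$.

Now pair the last sum in (6.4) with $e^{-2Kt}u_\alpha$ and integrate in time. By Hölder's inequality in t, the result is at most

$$C\,\frac n\tau\,\big(x_n^{1-\kappa}x_{n-1}^\kappa+x_{n-1}\big)\,x_n.$$

This C does not depend on η, K or T.

**Step 4: the recursion.** The operator $v\cdot\nabla_x$ is antisymmetric in X. We take the energy estimate for (6.4), using (6.1), (6.2), Step 3 and $\sum_{|\beta|=j}\binom\alpha\beta=\binom nj$. This gives

$$x_n\le C\,\frac n\tau\big(x_n^{1-\kappa}x_{n-1}^\kappa+x_{n-1}\big)+C_f\sum_{j=1}^{n-1}\binom njx_jx_{n-j}.$$

By Young's inequality,

$$C\,\frac n\tau\,x_n^{1-\kappa}x_{n-1}^\kappa\le\tfrac12x_n+C'(n/\tau)^\nu x_{n-1}.$$

Thus $z_n=\tau^{\nu n}x_n$ satisfies (5.1). The constant A depends only on d, k, the kernel and (H). The constant $B=C_f$ is uniform in τ, because $\tau^{\nu-1}\le T^{\nu-1}$. Lemma 9 gives

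$$x_n\le ML^n(n!)^\nu\tau^{-\nu n},$$

with L = 2A if κ < 1.

At t = τ, both $\partial_{v_i}$ and $\tau\partial_{x_i}$ are linear combinations of $H_{i,q}$ and $H_{i,q+1}$, with coefficients depending only on q. This proves (1.2), after multiplying L by a constant depending on q and M by $e^{KT}$.

For (1.3), let $\Omega=t^\nu(|D_v|+t|D_x|)$. By (1.2), $\|\Omega^nf(t)\|_{L^2}\le M(CL)^n(n!)^\nu$. Divide by $(2CL)^n(n!)^\nu$ and sum over n. Since $\sup_nr^n/n!\ge\frac12e^{r/2}$ for r ≥ 0, we obtain a uniform bound on $\|e^{c\Omega^\kappa}f(t)\|_{L^2}$. This is (1.3), up to a change of c. ∎

**Proof of Corollary 2.** Theorem 1.2 of [12] applies when 0 ≤ γ+2s ≤ 2. Under our hypotheses, it bounds every polynomially weighted derivative of f in (t,x,v), uniformly on [τ/2,T). For γ > 0 these bounds depend only on their order, τ, d, the kernel and (H).

Apply Theorem 1 on [t−τ/2, t] and use the Sobolev embedding. For the last assertion, apply Theorem 1 on [t/2, t]. ∎

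**Proof of Corollary 3.** The main theorem of [4] applies when γ > max{−2s, −1}. It states that a weak solution with all moments bounded on $[T_0,T_1]$ belongs to $L^\infty([t_0,T_1];\mathcal S)$ for every $t_0\in(T_0,T_1)$. For γ > 0 the moment hypothesis holds for every $T_0>0$, by Wennberg's moment production theorem as recalled in [4, §1].

The equation and the continuity of Q then give $f\in C^1([t_0,T_1];\mathcal S)$. The conservation laws and the entropy inequality give (H). Apply Theorem 1 to f, regarded as independent of x. ∎

## 7. Proof of Theorem 4

We place thin spherical shells at large velocities and show that they persist. He and Ji [9] used rough data at large velocities to obstruct Sobolev smoothing when γ+2s < 0.

**Moments.** Let $X=\langle v\rangle^2$, $X_*=\langle w\rangle^2$ and j ≥ 2. By (2.2), conservation of energy, Taylor's formula in ζ and convexity,

$$\mathbb E\big(\langle v'\rangle^{2j}+\langle w'\rangle^{2j}-X^j-X_*^j\big)\le C_j(X+X_*)^{j-2}\,\mathbb E\zeta^2.$$

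By (2.2) again, $|z|^\gamma\zeta^2\le C\theta^2XX_*(X+X_*)$. So the moments $\mathfrak m_r=\int f\langle v\rangle^rdv$ satisfy $\frac d{dt}\mathfrak m_{2j}\le C_j\mathfrak m_2\mathfrak m_{2j}$, uniformly over truncations of the kernel.

For a Schwartz datum, let f be a weak solution obtained as a limit of solutions with truncated kernels [16]. It satisfies

$$\mathfrak m_{2j}(t)\le e^{C_j\mathfrak m_2(0)t}\,\mathfrak m_{2j}(0).\tag{7.1}$$

**Proposition 10.** Fix η > 0, 0 < ε < ½ and a sequence $(\Gamma_n)$. Put

$$\varrho=\gamma/\eta+s\max(2,\,1+1/\eta).$$

There are a positive Schwartz datum and sequences $n_j,N_j\to\infty$ such that

$$\|\nabla^{n_j}f(t)\|_\infty\ge\Gamma_{n_j}N_j^{(1-2\varepsilon)n_j}\qquad\text{for }0\le t\le\min(j,N_j^{-\varrho-\varepsilon}).$$

*Proof. The datum.* Take $\chi\in C_c^\infty(-1,1)$ with 0 ≤ χ ≤ 1 and χ(0) = 1. Fix $j_0\ge2$ with $2j_0-3\ge\eta(2-\varrho)$. For radii $R_j\ge2^j$, to be chosen successively, put

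$$N_j=R_j^\eta,\qquad\varphi_j(v)=\chi\Big(\frac{N_j(|v|^2-R_j^2)}{R_j}\Big),\qquad f_0=e^{-|v|^2}+\sum_{j\ge j_0}R_j^{-2j}\frac{\varphi_j}{\|\varphi_j\|_{L^1}}.$$

The function $\varphi_j$ is supported in $||v|-R_j|\le1/N_j$. It satisfies $|\nabla^n\varphi_j|\le C_nN_j^n$ and $\int\varphi_j\approx\int\varphi_j^2\approx R_j^2/N_j$. Hence $f_0\in\mathcal S$, and $\mathfrak m_2(0)$ is bounded independently of the radii.

Write $K_j$ for constants that may depend on j and on the $R_i$ with i < j, but not on the $R_i$ with i ≥ j. Then $\mathfrak m_{2j}(0)\le K_j$. Dropping the index on R, N and φ, (7.1) gives

$$\mathfrak m_{2j}(t)\le K_j,\qquad\int_{|v|\ge R-1}f(t)\,dv\le K_jR^{-2j}\qquad(t\le j).\tag{7.2}$$

*Persistence.* The weak formulation reads

$$\frac d{dt}\int f\varphi\,dv=\iint f(v)f(w)\,I(v,w)\,dv\,dw,\qquad I=|z|^\gamma\int\mathbb E(\varphi'-\varphi)\,b_0\,d\theta.$$

If v ∉ supp φ, then I ≥ 0. So let v ∈ supp φ.

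Suppose that |w| ≤ R/4, so that |z| ≈ R. By (2.2), the argument of χ changes by two terms. One is independent of e and has size O(NRθ²). The other has mean zero and size O(Nθ|w|). Therefore

$$|\mathbb E(\varphi'-\varphi)|\le C\min\big(1,\ \theta^2(NR+N^2)\langle w\rangle^2\big).$$

By (2.4),

$$|I|\le CR^\gamma(NR+N^2)^s\langle w\rangle^2\le CN^\varrho\langle w\rangle^2.$$

If |w| > R/4, then Taylor's formula, (2.1) and the choice of $j_0$ give

$$|I|\le C|z|^\gamma(N|z|+N^2|z|^2)\le CN^2\langle w\rangle^3\le C_jN^\varrho\langle w\rangle^{2j}.$$

By (7.2), it follows that $\frac d{dt}\int f\varphi\ge-K_jN^\varrho R^{-2j}$. Initially $\int f_0\varphi\ge cR^{-2j}$. On the stated time interval we therefore have, for R large,

$$\int f(t)\varphi\,dv\ge(c-K_jN^{-\varepsilon})R^{-2j}\ge\tfrac c2R^{-2j}.\tag{7.3}$$

*Large derivatives.* Fix an integer $n=n_j\ge j$ with εηn ≥ 2j+3. We may assume that $\|\nabla^nf(t)\|_\infty<\infty$. Let

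$$G(r)=\int_{\mathbb S^2}f(t,r\omega)\,d\omega,\qquad h=N^{-1+\varepsilon},\qquad J=[R-h,R+h].$$

By (7.3) and (7.2),

$$\sup_JG\ge cNR^{-2j-2},\qquad h^{-1}\int_JG\le K_jN^{1-\varepsilon}R^{-2j-2}.$$

Taylor's formula and the equivalence of norms on polynomials of degree less than n give

$$\sup_JG\le C_n\Big(h^{-1}\int_JG+h^n\sup_J|G^{(n)}|\Big).$$

For R large, the first term on the right is at most half of the left side. Hence

$$\|\nabla^nf(t)\|_\infty\ge c_nN^{(1-\varepsilon)n}R^{-2j-2}\ge c_nR\,N^{(1-2\varepsilon)n}.$$

Choose $R=R_j$ large enough that also $c_nR\ge\Gamma_n$. None of these requirements depends on the later radii. ∎

**Proof of Theorem 4.** (a) For η ≤ 1 we have ϱ = s+(γ+s)/η. Since γ+s < 0, we can choose η so that ϱ < −1. Take ε = ¼. The time intervals in Proposition 10 then exhaust [0,∞).

(b) Take η = 1 if γ ≤ 0, so that ϱ = γ+2s. Take η large if γ > 0, so that ϱ is close to 2s. In either case we can choose ε with 0 < ϱ+ε < (1−2ε)κ′. Let $\Gamma_n=e^{n^2}$.

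If the supremum in (b) were finite for some c > 0, Cauchy–Schwarz in Fourier space would give

$$\|\nabla^nf(t)\|_\infty\le C^{n+1}(n!)^{1/\kappa'}\,t^{-(n+3/2)/\kappa'}.$$

At $n=n_j$ and $t=N_j^{-\varrho-\varepsilon}$, this contradicts Proposition 10 for large j. ∎

## References

1. J.-M. Barbaroux, D. Hundertmark, T. Ried, S. Vugalter, *Strong smoothing for the non-cutoff homogeneous Boltzmann equation for Maxwellian molecules with Debye–Yukawa type interaction*, arXiv, December 2015.
2. J.-M. Barbaroux, D. Hundertmark, T. Ried, S. Vugalter, *Gevrey smoothing for weak solutions of the fully nonlinear homogeneous Boltzmann and Kac equations without cutoff for Maxwellian molecules*, arXiv:1509.01444.
3. R. Alexandre, L. Desvillettes, C. Villani, B. Wennberg, *Entropy dissipation and long-range interactions*, Arch. Ration. Mech. Anal. 152 (2000), 327–355.
4. R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu, T. Yang, *Smoothing effect of weak solutions for the spatially homogeneous Boltzmann equation without angular cutoff*, arXiv:1104.5648.
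5. R. Alonso, Y. Morimoto, W. Sun, T. Yang, *Non-cutoff Boltzmann equation with polynomial decay perturbation*, arXiv:1812.05299.
6. J.-L. Chen, W.-X. Li, C.-J. Xu, *Sharp regularization effect for the non-cutoff Boltzmann equation with hard potentials*, arXiv:2305.02861.
7. R. Duan, W.-X. Li, L. Liu, *Gevrey regularity of mild solutions to the non-cutoff Boltzmann equation*, arXiv:2105.00474.
8. L.-B. He, *Sharp bounds for Boltzmann and Landau collision operators*, Ann. Sci. Éc. Norm. Supér. 51 (2018).
9. L.-B. He, J. Ji, *Regularity estimates for the non-cutoff soft potential Boltzmann equation with typical rough and slowly decaying data*, arXiv:2305.05856.
10. L.-B. He, J. Ji, W.-X. Li, *On the Boltzmann equation with soft potentials: existence, uniqueness and smoothing effect of mild solutions*, arXiv:2410.13205.
11. F. Hérau, D. Tonon, I. Tristani, *Regularization estimates and Cauchy theory for inhomogeneous Boltzmann equation for hard potentials without cut-off*, arXiv:1710.01098.
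12. C. Imbert, L. Silvestre, *Global regularity estimates for the Boltzmann equation without cut-off*, J. Amer. Math. Soc. 35 (2022); arXiv:1909.12729.
13. H.-G. Li, W.-X. Li, C.-J. Xu, *Local well-posedness for the Boltzmann equation with hard potentials*, arXiv:2602.19148.
14. W.-X. Li, L. Liu, H. Wang, *On the radius of analyticity and Gevrey regularity for the Boltzmann equation*, arXiv:2601.13560.
15. Y. Morimoto, S. Ukai, *Gevrey smoothing effect of solutions for spatially homogeneous nonlinear Boltzmann equation without angular cutoff*, J. Pseudo-Differ. Oper. Appl. 1 (2010).
16. C. Villani, *On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations*, Arch. Ration. Mech. Anal. 143 (1998), 273–307.
17. T.-F. Zhang, Z. Yin, *Gevrey regularity of spatially homogeneous Boltzmann equation without cutoff*, arXiv:1201.2048.
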